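\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{{\cal A}} \newcommand{\cB}{{\cal B}} \newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}} \newcommand{\cL}{{\cal L}} \newcommand{\cM}{{\cal M}}
\newcommand{\sect}[1]{\begin{center}{\bf #1}\end{center}}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}. }
\begin{document}

\begin{center}{\large\bf Traces of Random Unitary Matrices, the Determinant\\ and Dickman's Function}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{Abstract}
Let $U$ be a Haar distributed $n\times n$ unitary matrix. Sarnak asked how far the law of $(\tr U,\dots,\tr U^m)$ is from a Gaussian in total variation, as a function of $m$ and $n$. We find the asymptotic form of the joint density of these traces and $\det U$. It is the Gaussian density times an explicit factor of sine-Gordon type. From this we obtain an asymptotic formula for the distance, in terms of a Bessel function and Dickman's function, which holds throughout its passage from 0 to 1. For all smaller $m$ we show that the distance is $m\,\Gamma(n/m+1)^{-1+o(1)}$, the rate predicted by Johansson and Lambert for $m\ll\sqrt n$.

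\sect{I. Introduction}

The joint characteristic function of the traces $p_j=\tr U^j$, $1\le j\le m$, of a Haar distributed $n\times n$ unitary matrix is a Toeplitz determinant. For fixed $m$ the strong Szeg\H o theorem therefore shows that the $p_j/\sqrt j$ tend to independent standard complex Gaussians. Denote by $d(n,m)$ the total variation distance between these two laws on $\mathbb C^m$, that is, the largest difference of the probabilities of a Borel set. P.~Sarnak, in connection with the computation of zeros of $L$-functions, asked for the size of $d(n,m)$ when $m$ grows with $n$ (see \cite{JL}).

The answer involves the determinant. We write $E$ for Haar expectation. We let $\gamma$ be the measure under which the $p_j/\sqrt j$ are exactly independent standard complex Gaussians, $p_{-j}=\overline{p_j}$, and $\det U$ is an independent uniform point of the circle. The sign $\oint$ will denote the mean of a $2\pi$-periodic function along a horizontal line. We set $N=n/m$, $H_m=\sum_{j\le m}1/j$ and
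\[\vp(w)=\sum_{0<|j|\le m}\frac{p_j}{j}\,e^{-ijw},\qquad
\Psi(w)=(-1)^n\det U\;e^{H_m-inw+\vp(w)},\qquad \zeta=\oint\Psi,\tag{1.1}\]
and define $\sigma^2=E_\gamma|\zeta|^2$. Let $\cL$ be the density of $(\det U,p_1,\dots,p_m)$ with respect to $\gamma$. We shall show (Theorem 1) that as long as $\sigma$ is bounded
\[\cL\approx\exp\,(2\Re\zeta-\sigma^2),\tag{1.2}\]
with an error of at most $\sqrt m\,N^{-(1-\ep)N}$. The term linear in $\zeta$ disappears when we average over $\det U$, so the traces alone differ from Gaussians only to second order. The error in (1.2) is small enough to see this.

To describe the consequences let $\rho$ be Dickman's function, given by $\rho=1$ on $[0,1]$ and $u\rho'(u)=-\rho(u-1)$, and let
\[\Phi(s)=\int_0^\infty\Big(1-e^{-s}I_0(2\sqrt{sx})\Big)_+e^{-x}\,dx,\tag{1.3}\]
where $I_0$ is the modified Bessel function. Then $\Phi(s)\sim s/e$ as $s\to0$ and $\Phi(s)\to1$ as $s\to\infty$. Define $m_*$ by $n\rho(n/m_*+1)=1$, so that $m_*\sim n\log\log n/\log n$. Our main result (Theorem 2) is that as $n\to\infty$
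\[d(n,m)\sim\Phi\big(n\,\rho(n/m+1)\big),\tag{1.4}\]
uniformly for $m\ge c\,m_*$ with any fixed $c>0$. In particular
\[d\big(n,\lfloor m_*(1+t/\log n)\rfloor\big)\to\Phi(e^t).\tag{1.5}\]
We also show (Theorem 3) that uniformly for $1\le m\le m_*$
\[d(n,m)=m\,N^{-(1+o(1))N}.\tag{1.6}\]
When $m=o(m_*)$ we obtain only this logarithmic statement, and do not claim (1.4).

The subject began with the observation of P.~Diaconis and M.~Shahshahani \cite{DS} that many moments of the traces are exactly Gaussian. Diaconis conjectured superexponential convergence, and K.~Johansson \cite{J} proved it for a fixed linear combination of traces. For a single trace much more is now known \cite{CJL,I}. For the whole vector, C.~D\"obler and M.~Stolz \cite{DSt} obtained Wasserstein bounds by Stein's method. The work closest to ours is that of Johansson and G.~Lambert \cite{JL}. For $m$ almost up to $\sqrt n$ they bounded $d(n,m)$ by $\Gamma(N+1)^{-1}$ times an explicit correction, and they proved Wasserstein convergence for $m=o(n^{2/3})$. They expected the gamma factor to be the true order for $m\ll\sqrt n$. They left open what happens to $d(n,m)$ beyond $\sqrt n$, and in particular whether some other rate takes over. By (1.6) their rate is correct and persists, with the factor $m$, until the distance is of order one, and (1.4) describes the rest.

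The method has a parallel in the study of the characteristic function of $\tr U$ by C.~A.~Tracy and H.~Widom \cite{TW}. They integrate by parts to commute $\mathrm{diag}(1,\dots,n)$ through the Toeplitz matrix. Only terms from the two ends of the matrix survive, and the result is a relation in which $n$ appears as a coefficient. The quantity that links the two ends is their $U_n$, a weighted average of $\det U$, and the Toeplitz determinants satisfy $D_{n+1}D_{n-1}/D_n^2=1-U_n^2$. We use an exponentiated form of integration by parts, a translation by $h$, so that $n$ appears through the factor $e^{inh}$ (Sec.~IV). For imaginary $h$ this factor is small, and the relation says that the traces are nearly Gaussian. When $h$ is taken twice as far the determinant appears, and gives the term $\zeta$ (Sec.~V).

Several ideas are borrowed. The lowest orders of the relation are the Virasoro constraints \cite{AvM}, and its form resembles that of Nekrasov's equations \cite{BGG}. The vector fields of Sec.~III are a version, in the manner of Malliavin calculus, of the change of variables in \cite{J}. The function $\Psi$ is the first harmonic in Haldane's expansion of the density of a one-dimensional fluid \cite{H}. The normal approximation in Sec.~VI follows S.~Chatterjee \cite{Ch}.

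\sect{II. Moments}

The Schur functions, as polynomials in $p_1,p_2,\dots$, are orthonormal for $\gamma$. For Haar measure those with at most $n$ rows are orthonormal and the others vanish. Hence
\[E|Y|^2\le E_\gamma|Y|^2\tag{2.1}\]
for polynomials $Y$ in $p_1,p_2,\dots$ and for their limits. If $\psi(x)=\sum_{j\ne0}\psi_je^{ijx}$ we write
\[\tr\psi=\sum\psi_j\,p_j,\qquad\langle\psi\rangle=\sum_{j>0}j\,\psi_j\psi_{-j}.\]
For a real trigonometric polynomial $\psi$, (2.1) gives
\[E\,e^{\tr\psi}\le E_\gamma\,e^{\tr\psi}=e^{\langle\psi\rangle}.\tag{2.2}\]

A Gaussian integration shows that $\sigma^2$ is the coefficient of $z^n$ in $\exp\sum_{j\le m}(z^j+z^{-j})/j$. Thus
\[\sigma^2=\sum_{l\ge0}a_l\,a_{n+l},\qquad\text{where}\quad\sum a_lz^l=\exp\sum_{j\le m}z^j/j.\]
Here $a_l$ is the probability that a permutation of $l$ letters has no cycle longer than $m$. We use the known facts \cite{F,dB}
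\[\rho\Big(\frac lm\Big)\le a_l\le\rho\Big(\frac{l+1}{m+1}\Big),\tag{2.3}\]
\[\log\rho(u)\sim-u\log u,\qquad\rho'(u)/\rho(u)\sim-\log u\qquad(u\to\infty).\tag{2.4}\]
The $a_l$ are nonincreasing and equal 1 for $l\le m$, and $l\,a_l=a_{l-1}+\dots+a_{l-m}\le m\,a_{l-m}$ for $l\ge m$. Summing in blocks of length $m$ we find that
\[(n+m)\,a_{n+m}\le\sigma^2\le\sum_{k\ge1}(n+km)\,a_{n+km}=\big(1+O(1/N)\big)(n+m)\,a_{n+m}.\]
Therefore, for $N\ge1$,
\[n\,\rho(N+1)\le\sigma^2\le Cm/\lfloor N\rfloor!,\tag{2.5}\]
and
\[\sigma^2\sim n\,\rho(N+1)\quad\text{if } N\to\infty\text{ and }N\log N=o(m).\tag{2.6}\]

In Secs.~III--VI we fix $\ep\in(0,1/20)$, take $N$ sufficiently large and assume $m\le N^{2N}$. We set
\[\lambda=(\tfrac12-\ep)\log N,\qquad\tau=\lambda/m,\qquad\delta=e^{-n\tau}=N^{-(1/2-\ep)N},\qquad R=e^{(1+\ep)\lambda},\]
\[L=\lceil N\log^2N\rceil,\qquad q=\lceil N^{1+\ep/2}\rceil,\qquad A=\sqrt q.\]
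Thus $R\le N^{(1-\ep)/2}$, $AR\lambda^2=o(N)$ and $L\log N=o(q)$. The letter $K$ denotes a large constant depending only on $\ep$, and the constants $C,c$ may depend on both. We write $X\lesssim Y$ for $|X|\le e^{CN}Y$, so that powers of $N$ and of $\log m$ are $\lesssim1$. A quantity is {\it negligible} if it is $O(e^{-cL})$. It remains so after multiplication by a fixed power of $N^N$ or of $m$.

\sect{III. Integration by parts}

The eigenvalues $e^{i\theta_a}$ have density proportional to $\Delta^2$, where $\Delta=\prod_{a<b}\sin\frac{\theta_a-\theta_b}2$. We use the coordinates
\[y_0=\sum\theta_a\pmod{2\pi},\qquad y_j=p_j/(ij)\quad(0<|j|\le m),\]
for which $y_{-j}=\overline{y_j}$ and $\pl y_j/\pl\theta_a=e^{ij\theta_a}$. This Jacobian has full rank almost everywhere when $n>2m$, so $\cL$ exists. We write $\pl_j=\pl/\pl y_j$, and for $\beta(x)=\sum_{|j|\le2m}\beta_je^{-ijx}$ we define
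\[\pl_\beta=\sum_{|j|\le m}\beta_j\,\pl_j,\qquad\|\beta\|=m\oint|\beta|.\]
In this section we show that, outside a very small set, a derivative $\pl_\beta$ can be removed from a test function at the cost of a factor $CA\|\beta\|$.

Let $Q(w)=\prod_a\sin\frac{w-\theta_a}2$. Then
\[\frac{Q'(w)}{Q(w)}=\pm i\Big(\frac n2+S(w)\Big),\qquad
S(w)=\sum_{j\ge1}p_{\pm j}\,e^{\mp ijw}=\sum_a\frac1{e^{\pm i(w-\theta_a)}-1},\tag{3.1}\]
with the upper signs for $\Im w<0$ and the lower signs for $\Im w>0$. Put
\[\Xi=(Am)^{-2q}\oint S(x-i/m)^q\,S(x+i/m)^q.\tag{3.2}\]
For real $\theta$ the integrand is $|S(x-i/m)|^{2q}$. Since $\sum je^{-2j/m}\le m^2/4$, (2.1) gives $E\,\Xi\le4^{-q}$. Call a real $\theta$ {\it good} if $\Xi\le2$. Let $\Omega_r$ be the set of complex points which are within $r/n$ of a good point in each coordinate.

At a good point subharmonicity gives $|S(w)|\le(Cm)^{1/2q}Am\le CAm$ for $|\Im w|\ge2/m$. Now $n+2\Re S(x-2i/m)$ is a sum of Poisson kernels, and so
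\[\sum_a\omega(x-\theta_a)\le Cn,\qquad\text{where}\quad\omega(x)=\frac m{1+m^2\,\mathrm{dist}(x,2\pi\mathbb Z)^2}.\tag{3.3}\]
For $|\Im w|\ge1/4m$ the $a$th term in (3.1) has derivative at most $Cm\,\omega(\Re w-\theta_a)$. Hence $|S'|\le Cmn$ there, and passing from the good point into $\Omega_r$, $r\le A$, changes $S(w)$ by $O(rm)$. It follows that on $\Omega_A$
\[|S(w)|\le CAm\quad(|\Im w|\ge2/m),\qquad|S(w)|\le Cn\quad(|\Im w|\ge1/4m).\tag{3.4}\]
By the Schwarz and Minkowski inequalities it also follows that $|\Xi|\le(2^{1/2q}+C/A^2)^{2q}\le C$ on $\Omega_{1/A}$.

Fix a function $0\le\vartheta\le1$, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$, with $|\vartheta^{(l)}|\le C^{l+1}l!^2$. Our cutoff is $\Theta=\vartheta(\Xi)$. In Secs.~III--V norms of random variables refer to Haar measure.

\stm{Lemma 1} There is a constant $C_1$ with the following property. Let $F$ be a smooth function of $y$, let $D$ be a product of at most $2L$ operators $\pl_\beta$, and let $b$ be the product of the corresponding numbers $C_1A\|\beta\|$. If $Y(\theta)$ is periodic, holomorphic and bounded by 1 on $\Omega_A$ then
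\[|E(\Theta\,Y\,DF)|\le2b\,\|F\|_{3/2}.\tag{3.5}\]
If $Y$ has these properties on $\Omega_{1/A}$ and $1\le l\le L$ then
\[|E(\vartheta^{(l)}(\Xi)\,Y\,DF)|\le e^{-q/3}\,b\,\|F\|_{3/2}.\tag{3.6}\]

We may assume that each $\|\beta\|=1$. The first step is to lift $\pl_\beta$ to a vector field in $\theta$. Let $\chi$ be smooth, equal to 1 on $[-1,1]$ and supported in $[-2,2]$, and set
\[\Pi(x)=\sum_j\chi(j/m)\,e^{-ijx},\qquad P_\pm(x)=\sum_{j\ge1}\chi(j/4m)\,p_{\pm j}\,e^{\mp ijx}.\]
The $P_\pm$ are obtained from $S(x\mp2i/m)$ by Fourier multipliers which are fixed smooth compactly supported functions of $j/m$. So $|P_\pm(x)|\le CAm$ on $\Omega_A$ for real $x$. On trigonometric polynomials of degree at most $2m$ define
\[Mv=\frac1n\sum_av(\theta_a)\,\Pi(\cdot-\theta_a)-\Pi*v=\frac1n\,\Pi*\big((P_++P_-)\,v\big).\]
The second form shows that $M$ has norm at most $CA/N\le1/2$ in both $L^1$ and $L^\infty$. Let
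\[v=n^{-1}(I+M)^{-1}\beta,\qquad V=\sum_av(\theta_a)\,\pl/\pl\theta_a.\]
The first form shows that $\sum_av(\theta_a)e^{ij\theta_a}=\beta_j$ for $|j|\le m$. Thus $V$ acts on functions of $y$ as $\pl_\beta$.

We have $\oint|v|\le2/nm$, and so $|v(\theta_a)|\le C/n$ on $\Omega_A$. Since $v$ is reproduced by a kernel bounded by $C\omega$, (3.3) and Bernstein's inequality give
\[\sum_a\big(|v'(\theta_a)|+m|v(\theta_a)|\big)\le C.\]
The divergence of $V$ with respect to $\Delta^2d\theta$ is
\[\sum_av'(\theta_a)+\sum_{a\ne b}v(\theta_a)\cot\frac{\theta_a-\theta_b}2+\sum_a\frac{\pl v}{\pl\theta_a}(\theta_a),\]
where the last derivative acts on the coefficients of $v$. For $v=e^{ilx}$ with $l>0$ the first two sums add up to $i(np_l+\sum_{0<k<l}p_kp_{l-k})$. In general they therefore add up to
\[i\oint v\,(nP_++P_+^2-nP_--P_-^2)=O(A).\]
Also $\pl v/\pl\theta_a=-(I+M)^{-1}(\pl M/\pl\theta_a)\,v$ is bounded by $Cmn^{-1}(|v'(\theta_a)|+m|v(\theta_a)|)$, so the last sum is $O(1)$. Thus on $\Omega_A$ the field $V$ is holomorphic, with components $O(1/n)$ and divergence $O(A)$.

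Now integrate by parts, applying the $k\le2L$ operators $-V-\mathrm{div}\,V$ to $\vartheta^{(l)}(\Xi)\,Y$. Start on the polydisc of radius $r/n$ about a good point and shrink the radius by $r/kn$ at each step. By Cauchy's estimate each step multiplies the bound for a holomorphic function by at most $C(A+k/r)$.

Where $\Xi<1$ the cutoff is locally constant. There we take $r=A$ and obtain at most $(C_1A)^k$ if $l=0$, and zero otherwise. Where $1\le\Xi\le2$ we take $r=1/A$, so that $\Xi$ is bounded on the polydisc. We obtain $\sum_{t\le k}\vartheta^{(l+t)}(\Xi)\,Y_t$ with $\sum|Y_t|\le(CAL)^k$, and this is at most $N^{CL}$. Since $E(1_{\Xi\ge1}|F|)\le4^{-q/3}\|F\|_{3/2}$ and $L\log N=o(q)$, the lemma follows.

\sect{IV. The translation relation}

Moving one eigenvalue from $w$ to $w+h$ adds $\int_w^{w+h}e^{ijx}dx$ to $y_j$. We split this displacement into its positive and negative frequencies, smoothly. Let $\kappa$ be the trapezoidal function which equals 1 on $[1/\lambda,1]$ and has support $[-1/\lambda,1+2/\lambda]$. Then $\kappa(\xi)+\kappa(-\xi)=1$ on $[-1,1]$. Define
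\[\beta^\pm_j(w,h)=\kappa(\pm j/m)\int_w^{w+h}e^{ijx}\,dx,\qquad T^\pm(w,h)=\exp_L\big(\pl_{\beta^\pm(w,h)}\big),\]
where $\exp_L(x)=\sum_{k\le L}x^k/k!$.

Suppose that $|h|\le K\tau$ and that the segment $[w,w+h]$ lies in the strip $-(1+\ep)\tau\le\pm\Im x\le2K\tau$. Then the function $\kappa(\pm\xi)e^{-m\xi\Im x}$ and its derivative are $O(\lambda R)$, and hence so is the $L^1$ norm of its Fourier transform. Poisson summation gives
\[\|\beta^\pm(w,h)\|\le C\lambda^2R,\qquad\text{so that}\quad C_1A\|\beta^\pm(w,h)\|\le N.\tag{4.1}\]
In Lemma 1 such a $T^\pm$ therefore costs at most $e^N$.

In the next section we shall need an extra factor in the measure. Call $\psi=\psi_++\psi_-$ {\it admissible} if
\[\psi_+(x)=-s\log(1-e^{i(x-u)}),\qquad\psi_-(x)=s\log(1-e^{i(u'-x)}),\tag{4.2}\]
where $-1\le s\le1$, $\Im u\le-\tau-1/m$, $\Im u'\ge\tau+1/m$ and $|u-u'|\le3\tau$. This class is closed under complex conjugation, and $|\psi_\pm'(x)|\le m$ for $\pm\Im x\ge-\tau$. We claim that
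\[e^{\tr\psi}\lesssim1\quad\text{on }\Omega_A.\tag{4.3}\]
At a good point $\Re\tr\psi=s\Re\big(i\int_u^{\bar u'}S\big)=O(A\lambda)$. For $|\Im x|\le1/m$ we have both $|\psi'|\le2m$ and
\[\psi'(x)=s\Big(-i+\tfrac12\cot\tfrac{u-x}2-\tfrac12\cot\tfrac{u'-x}2\Big),\]
and these give $|\psi'(x)|\le C+C\lambda^2\omega(\Re(x-u))$. By (3.3), passing into $\Omega_A$ changes $\tr\psi$ by $O(A\lambda^2)$. This proves (4.3).

For $G(w)=\sum G_j(y)e^{ijw}$, smooth in $y$ and analytic near the real axis, define
\[\cD_\psi(G)=E\;\Theta\,e^{\tr\psi}\Big(\sum_{|j|\le m}\pl_{-j}G_j+i\sum_j\mathrm{sgn}(j)\,p_j\,G_j+\oint\psi'G\Big).\tag{4.4}\]
Without the cutoff, and with $E_\gamma$ in place of $E$, this would vanish by Gaussian integration by parts. Call $G$ {\it normalized} if $G=\pl_\beta^kG^0$ with $k\le L$, where $G^0$ has only frequencies $j\ge0$, is analytic for $\Im w\ge-\tau$, and satisfies
\[(C_1A\|\beta\|)^k\,\sup_{t\ge-\tau}\oint\|G^0(x+it)\|_{3/2}\le1.\]

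\stm{Lemma 2} If $\psi$ is admissible and $G$ or its complex conjugate is normalized, then $\cD_\psi(G)\lesssim m\,\delta^{1-\ep}$.\medskip

Since $\overline{\cD_\psi(G)}=\cD_{\bar\psi}(\bar G)$ we may assume $G$ normalized. Let $e_a$ be the $a$th unit vector. For real $h$ and periodic $f_a$, translation of $\theta_a$ gives
\[\sum_aE\,\frac{\Delta(\theta+he_a)}{\Delta(\theta)}\,f_a(\theta)=\sum_aE\,\frac{\Delta(\theta-he_a)}{\Delta(\theta)}\,f_a(\theta-he_a).\tag{4.5}\]
We take $f_a=\Theta\,e^{\tr\psi}f^+(\theta_a)$, where
\[f^+(w)=e^{\psi_+(w+h)-\psi_+(w)}\,T^+(w,h)\,G(w),\]
and we also define
\[f^-(w)=e^{\psi_-(w-h)-\psi_-(w)}\,T^-(w,-h)\,G(w-h).\]
Write $w=\theta_a$. By Taylor's formula, replacing $\theta$ by $\theta-he_a$ acts on functions of $y$, to all orders in $h$, as $\exp(\pl_{\beta^+(w,-h)}+\pl_{\beta^-(w,-h)})$. Since $\beta^+(w-h,h)=-\beta^+(w,-h)$ we get
\[f_a(\theta-he_a)=\Theta(\theta-he_a)\,e^{\tr\psi}f^-(\theta_a)+O(h^{L+1}).\]

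The sums over $a$ are sums of residues. If $\oint_\downarrow$ and $\oint_\uparrow$ are taken below and above the real axis, then for $f$ periodic and analytic between the two lines
\[2i\sin\frac h2\;\sum_a\frac{\Delta(\theta+he_a)}{\Delta(\theta)}\,f(\theta_a)=\Big(\oint_\downarrow-\oint_\uparrow\Big)\frac{Q(w+h)}{Q(w)}\,f(w).\]
So if we set
\[\cA(h)=e^{inh/2}\,E\;\Theta\,e^{\tr\psi}\Big(\oint_\uparrow\frac{Q(w+h)}{Q(w)}f^+(w)-\oint_\downarrow\frac{Q(w-h)}{Q(w)}f^-(w)\Big),\]
\[\cB(h)=e^{inh/2}\,E\;\Theta\,e^{\tr\psi}\Big(\oint_\downarrow\frac{Q(w+h)}{Q(w)}f^+(w)-\oint_\uparrow\frac{Q(w-h)}{Q(w)}f^-(w)\Big),\]
then (4.5) becomes
\[\cA(h)=\cB(h)+{\cal E}(h)+O(h^{L+1}).\tag{4.6}\]
Here $\cal E$ is the Taylor polynomial of degree $L$ of the term arising from $\Theta(\theta-he_a)-\Theta(\theta)$. Differentiating and using (3.1) we find that $\cA'(0)=\cD_\psi(G)$.

Let us show that $\cal E$ is negligible for $|h|\le K\tau$. Define $\Xi_{w,h}$ by (3.2), after adding to $S$ the term for an eigenvalue at $w-h$ and subtracting the term for one at $w$. For $|\Im w|\le1/2m$ and $|h|\le1/n$ this changes $S(x\pm i/m)$ by $O(m/N)$. So $\Xi_{w,h}$, like $\Xi$, is holomorphic and bounded on $\Omega_{1/A}$. With $w=\theta_a$,
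\[\Theta(\theta-he_a)-\Theta(\theta)=\sum_{l=1}^L\vartheta^{(l)}(\Xi)\,(\Xi_{w,h}-\Xi)^l/l!+O(h^{L+1}).\]
We apply the residue formula on the lines $\Im w=\pm1/2m$, where $Q(w-h)/Q(w)$ is bounded by (3.4), and then use (3.6). The result is an analytic function of $h$ which is $\lesssim e^{-q/3}$ for $|h|\le1/n$. Its Taylor polynomial is therefore $\lesssim(Kn\tau)^Le^{-q/3}$ for $|h|\le K\tau$, and this is negligible.

We now use the variable $z=h/\tau$. By (4.6), a conformal map and Schwarz's lemma we have the following.

\medskip\noindent$(*)$ If $\cA$ and $\cB$ are analytic and bounded by $N^{CN}$ on a fixed convex domain in $|z|<K$ which contains 0, then $\cA-\cB$ is negligible on each fixed compact subset.\medskip

In each of the four integrals choose the line so that the segment $[w,w\pm h]$ lies in the same half-plane as $w$, with its nearer end at distance $2/m$ from the real axis. By (3.1) and (3.4) the factors $e^{inh/2}Q(w\pm h)/Q(w)$ are then, on $\Omega_A$, $\lesssim1$ in $\cA$ and $\lesssim|e^{inh}|=\delta^{\Im z}$ in $\cB$.

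In $\cA$ the operator $T^+$ and the function $\psi_+$ are used above the axis, and $T^-$ and $\psi_-$ below it. So the only restriction on $h$ is that $G(w-h)$ be evaluated in $\Im(w-h)\ge-\tau$. In $\cB$ it is enough that the segments stay within $\tau$ of the axis. Thus (3.5), (4.1) and (4.3) give, for $|z|<K$,
\[\cA\lesssim1\quad(\Im z<1-\ep/4),\qquad\cB\lesssim\delta^{\Im z}\quad(|\Im z|<1-\ep/4).\]
By $(*)$ we have $\cA\lesssim\delta^{1-\ep/2}$ on the segment $\Im z=1-\ep/2$, $|\Re z|\le K/2$. Consider the half-disc lying below this segment. If $K$ is large, the segment has harmonic measure at least $1-\ep/2$ at every point of $|z|\le1/2$. Hence $\cA\lesssim\delta^{1-\ep}$ for $|z|\le1/2$, and Cauchy's estimate for $\cA'(0)$ gives the lemma.

\sect{V. The determinant term}

We now take $\psi=0$ in the relation and let the segments in $\cB$ cross the real axis. There $\cB$ can be evaluated by means of Lemma 2. To state the result put $t_j=\frac12(1-\tau|j|)_+$ and
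\[\ell_j=\frac{e^{-ijw}}j\,\big(1+t_j(e^{-ijh}-1)\big)\quad(0<|j|\le m),\tag{5.1}\]
with $\ell_j=0$ otherwise. Define
\[\Psi(w,h)=(-1)^n\det U\;e^{-inw+\tr\ell-\langle\ell\rangle},\]
so that $\Psi(w,0)=\Psi(w)$.

Suppose $|\Im w|\le(1+\ep)\tau$ and $|h|\le K\tau$. Then $\ell_j=e^{-ij\Re w}/j+O(R\tau)$, and the first terms are the coefficients of a purely imaginary function. So $\langle\Re\ell\rangle\le C\lambda^2R^2\le N^{1-\ep/2}$. Also $\langle\ell\rangle=-H_m+O(\lambda)$. By (2.2),
\[\|e^{s\tr\ell}\|_6\lesssim1\quad(0\le s\le1),\qquad e^{-\langle\ell\rangle}\lesssim m.\tag{5.2}\]

\stm{Lemma 3} Let $\Im w=-(1+\ep)\tau$ and $|h/\tau-z_0|\le\ep/4$, where $z_0=(2+3\ep/2)\,i$. Then for smooth $F(y)$
\[E\;\Theta\Big(e^{inh/2}\,\frac{Q(w+h)}{Q(w)}\,T^+(w,h)F+2i\sin\frac h2\;\Psi(w,h)\,F\Big)\lesssim\delta^{2-\ep}\,\|F\|_2.\]

Let $\psi$ be given by (4.2) with $s=1$, $u=w$ and $u'=w+h$. It is admissible, and factoring the sines gives
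\[e^{inh/2}\,\frac{Q(w+h)}{Q(w)}=(-1)^ne^{-inw}\,e^{iy_0}\,e^{\tr\psi},\qquad|e^{-inw}|\le\delta.\tag{5.3}\]
We have $\psi_j=e^{-ijw}/j$ for $j>0$ and $\psi_j=e^{-ij(w+h)}/j$ for $j<0$, so $e^{\langle\psi\rangle}=1-e^{ih}$. Write $\beta=\beta^+(w,h)$ and define $g(x)=\sum g_je^{ijx}$ by
\[g_0=\beta_0=h/2,\qquad i\,\mathrm{sgn}(j)\,g_j=\psi_j-\ell_j\quad(j\ne0).\]
Since $t_j=\kappa(-|j|/m)$, the choice (5.1) is exactly the one for which $g_j=\beta_{-j}$ when $|j|\le m$. If $\alpha=\langle\psi\rangle-\langle\ell\rangle$ it follows that
\[\oint\psi'g+\pl_\beta\tr\ell=-\sum_j|j|\,(\psi_j+\ell_j)(\psi_{-j}-\ell_{-j})=-2\alpha.\tag{5.4}\]
By (5.2), $e^\alpha\lesssim1$.

For $0\le s\le1$ we set
\[F^0_s=e^{(1-s)\tr\ell}\,e^{iy_0}F,\qquad F_s=\exp_L(s\pl_\beta)\,F_s^0,\qquad
J(s)=e^{(1-s^2)\alpha}\,E\,\Theta\,e^{s\tr\psi}F_s.\]
H\"older's inequality and (5.2) give $\|F_s^0\|_{3/2}\lesssim\|F\|_2$. Now $\pl_\beta\tr\ell$ is a constant of size at most $N^C$, and
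\[\frac{dF_s}{ds}=\big(\pl_\beta-s(\pl_\beta\tr\ell)\big)\exp_{L-1}(s\pl_\beta)\,F_s^0-(\tr\ell)\,F_s.\]
By Lemma 1, replacing $\exp_{L-1}$ by $\exp_L$ changes $J'(s)$ by $\lesssim(N^L/L!)\,\|F\|_2$. Comparing with (4.4) and using (5.4) we see that
\[J'(s)=e^{(1-s^2)\alpha}\,\cD_{s\psi}(g\,F_s),\]
apart from a negligible multiple of $\|F\|_2$.

Split $g$ into its parts with frequencies $j\ge0$ and $j<0$. Consider the first on a line $\Im x\ge-\tau$ and the second on a line $\Im x\le\tau$. After the phase $e^{-ij\Re w}$ is removed, the Fourier coefficients of either part have absolute sum at most $N^C$ and total variation at most $N^C/m$. Summation by parts shows that its $L^1$ norm is at most $N^C\log(2m)/m\lesssim1/m$. So Lemma 2, applied to each term of $\exp_L$, gives
\[J(1)-J(0)\lesssim\delta^{1-\ep}\,\|F\|_2.\]

Finally, $e^{iy_0}\,T^+F=\exp_L(\pl_\beta-ih/2)(e^{iy_0}F)$. This differs from $e^{-ih/2}F_1$ by terms of total degree greater than $L$ in $\pl_\beta$ and $h$, whose contribution is negligible by Lemma 1. So by (5.3) the first term in the lemma is $(-1)^ne^{-inw}e^{-ih/2}J(1)$, up to a negligible error. Since $e^{-ih/2}(1-e^{ih})=-2i\sin(h/2)$, the second term is $-(-1)^ne^{-inw}e^{-ih/2}J(0)$. The lemma follows.

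\medskip From now on $\tilde m=\lfloor m/2\rfloor$.

\stm{Lemma 4} For smooth functions $G_j(y)$, $\tilde m<j\le m$,
\[E\;\Theta\sum_j\Big(\pl_{-j}G_j+ip_j\,G_j+G_j\,\pl_{-j}(2\Re\zeta)\Big)\lesssim m\,\delta^{2-2\ep}\Big(\sum_j\|G_j\|_2^2\Big)^{1/2}.\]

Assume that the last sum equals 1, and form $\cA$ and $\cB$ with $\psi=0$ and $G=\sum G_je^{ijw}$. They are now entire, and $\oint\|G(w)\|_2\lesssim1$ on every line within $2K\tau$ of the axis. The argument of Sec.~IV thus gives $\cA\lesssim1$ on the whole disc $|z|<K$.

To bound $\cB$ for $|z|<3$ and $0\le\Im z<2+2\ep$, take its two lines to be $\Im w=\mp(1+\ep)\tau$. Then (4.1) still applies. The modulus of a sine increases with the distance of its argument from the real axis. So we can bound $|Q(w\pm h)|$ by moving its argument vertically to distance $2\tau$ from the axis on the side of $w$. By (3.4) the ratios of $Q$'s are then at most $N^{CN}$ on $\Omega_A$. For $-1/2<\Im z<0$ we have the earlier bound on $\cB$. Hence $(*)$ shows that $\cA-\cB$ is negligible for $|z-z_0|\le\ep/4$.

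On this disc Lemma 3 evaluates the first integral in $\cB$. Its complex conjugate, with $(w,h)$ replaced by $(\bar w,-\bar h)$, evaluates the second. We obtain $\cA-\cM\lesssim\delta^{2-\ep}$ there, where
\[\cM(h)=-2i\sin\frac h2\;E\;\Theta\oint\Big(\Psi(w,h)\,G(w)-\overline{\Psi(\bar w,-\bar h)}\,G(w-h)\Big).\]
This function is entire, and taking $w$ real in (5.2) shows that $\cM\lesssim1$ for $|z|<K$. We apply the three circles theorem with center $z_0$ and radii $\ep/4$, $3$ and $K-3$. If $K$ is large it gives $\cA-\cM\lesssim\delta^{2-2\ep}$ for $|z|\le1/2$, and so
\[\cA'(0)-\cM'(0)\lesssim m\,\delta^{2-2\ep}.\]
For real $w$ we have $\pl_{-j}\Psi=ie^{ijw}\Psi$ and $\pl_{-j}\overline\Psi=-ie^{ijw}\overline\Psi$. Therefore $\cM'(0)=-E\,\Theta\sum G_j\,\pl_{-j}(\zeta+\bar\zeta)$. Since $\cA'(0)=\cD_0(G)$, this is the assertion.

\sect{VI. The density}

\stm{Theorem 1} Fix $\ep>0$ and $s_0>0$, and suppose that $\sigma^2\le s_0$.

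(i) If $N$ is sufficiently large there is a set $B$ such that
\[\gamma(B^c)+E_\gamma\big|\cL-1_B\,e^{2\Re\zeta-\sigma^2}\big|\le\sqrt m\,N^{-(1-\ep)N}.\]

(ii) If $N\to\infty$ and $N\log N=O(\log m)$, then under $\gamma$ the variable $\zeta/\sigma$ tends in law to a standard complex Gaussian.\medskip

In this section norms refer to $\gamma$ unless we say otherwise. It is enough to prove (i) with the bound $O(\eta)$, where $\eta=\sqrt m\,N^{-(1-4\ep)N}$. By (2.4) and (2.5) we have $\sigma^2\ge mN^{-(1+\ep)N}$. So our standing assumption on $m$ holds, and
\[e^{CN}\big(\sqrt m\,\delta^{2-2\ep}+m\,\delta^3\big)=O(\eta),\qquad\eta\to0.\]

Let $\cF$ be the $\sigma$-field generated by $y_0,\dots,y_{\tilde m}$. A tilde will indicate that $m$ is replaced by $\tilde m$. By the {\it upper variables} we mean the real and imaginary parts of $\sqrt{2/j}\,p_j$ for $\tilde m<j\le m$. We replace $2\Re\zeta$ by
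\[X=2\Re\oint_{\Im w=-\tau}\Psi(w)\;\vartheta\big(\Re\vp(w)/N\big).\]
By (2.2) and the estimate preceding (5.2), $\Re\vp(w)$ has Gaussian tails with variance $O(N^{1-\ep/2})$. So $X-2\Re\zeta$ and its gradient are negligible in $L^2$, both for Haar measure and for $\gamma$.

The integrand is $\lesssim m\delta$. The derivative of $\vp$ along a unit vector in the upper variables has norm $O(R/\sqrt m)$ in $L^2(dw)$. Hence the gradient and the Hessian of $X$ in these variables have norms bounded everywhere by numbers
\[b_1\lesssim\sqrt m\,\delta,\qquad b_2\lesssim\delta.\tag{6.1}\]

Let $\Lambda(t)=\log E_\gamma(e^{tX}|\cF)$, and let $\nu$ be the probability measure $e^{X-\Lambda(1)}\gamma$. We first show that
\[\|\cL-e^{X-\Lambda(1)}\|_1=O(\eta).\tag{6.2}\]
Let $f$ be the density with respect to $\nu$ of the image under $y$ of $\Theta$ times Haar measure. The density of $\gamma$ is proportional to $\exp(-\sum_{j>0}jy_jy_{-j})$, and $-jy_j=ip_j$. So the left side in Lemma 4, with $X$ in place of $2\Re\zeta$, equals $-\int\sum G_j\,\pl_{-j}f\,d\nu$ in the weak sense. Taking $G_j=W_j/\sqrt j$ with $\sum|W_j|^2\le1$, we see that $f$ has a weak gradient in the upper variables and that
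\[\int|\nabla f|\,d\nu\lesssim\sqrt m\,\delta^{2-2\ep}.\]

A probability measure $e^{-W}dx$ with $W''\ge1/2$ satisfies $E|f-Ef|\le CE|\nabla f|$ with an absolute constant \cite{BL}. By (6.1) this applies to $\nu$ conditioned on $\cF$. Since $\nu$ and $\gamma$ agree on $\cF$ and $E(1-\Theta)\le4^{-q}$, we get
\[\|\cL-e^{X-\Lambda(1)}\|_1\le\|\tilde\cL-1\|_1+O(\eta).\]
The same argument with $X=0$, using Lemma 2 instead of Lemma 4, gives
\[\|\cL-1\|_1\le\|\tilde\cL-1\|_1+\sqrt m\,N^{-(1/2-2\ep)N}\]
under the standing assumption alone. We apply this with $\tilde m,\lfloor\tilde m/2\rfloor,\dots$ in place of $m$. At each step $N$ is at least doubled, and for $m=0$ the density is 1 because $\det U$ is uniform. Hence $\|\tilde\cL-1\|_1\le\eta$, and (6.2) follows.

It remains to compute $\Lambda$. Condition on $\cF$, and let $X_1$ and $X_2$ be the conditional mean and variance of $X$. If $P_u$ is the Ornstein-Uhlenbeck semigroup in the upper variables and
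\[Y=\int_0^\infty e^{-u}\,\nabla X\cdot P_u\nabla X\,du,\]
then $\mathrm{Cov}(X,F(X))=E_\gamma(YF'(X))$ for smooth $F$, and $|\nabla Y|\le2b_1b_2$. Denote by $E_t$ the expectation weighted by $e^{tX}$. Then $\Lambda'(t)=X_1+t\,E_tY$ and $E_0Y=X_2$. When $|t|\,b_2\le1/2$ the weighted measure satisfies the Poincar\'e inequality with constant 2 \cite{BrL}, so that $|dE_tY/dt|=|\mathrm{Cov}_t(X,Y)|\le4b_1^2b_2$. Thus
\[|\Lambda(t)-tX_1-t^2X_2/2|\le2|t|^3\,b_1^2\,b_2\qquad(|t|\,b_2\le1/2).\tag{6.3}\]

Next we claim that
\[\|X_1\|_1+\|X_2-2\sigma^2\|_1=O(\eta).\tag{6.4}\]
Here we may replace $X$ by $2\Re\zeta$. Then $X_1=2\Re\tilde\zeta$, and $\tilde\sigma\lesssim\sqrt m\,\delta^2$ by (2.5). The mean of $X_2$ is $2\sigma^2-2\tilde\sigma^2$. With $r(x)=2\sum_{\tilde m<j\le m}\cos(jx)/j$, integration over the upper variables gives
\[X_2=2\oint\!\!\oint\tilde\Psi(x)\overline{\tilde\Psi(x')}\,\big(e^{r(x-x')}-1\big)+2\Re\oint\!\!\oint\tilde\Psi(x)\tilde\Psi(x')\,\big(e^{-r(x-x')}-1\big).\]
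As in (5.2), $\|\tilde\Psi(x-it)\|_4\lesssim me^{-nt}$ for $0\le t\le2\tau$. Summation by parts gives $|r(u-it)|\le Ce^{mt}/(1+m|u|)$ for $|u|\le\pi$ and $t\ge0$. We move the arguments of both factors $\tilde\Psi$ down by $2\tau$. This shows that the second term, and the part of the first which is linear in $r$, have $L^1$ norm $\lesssim m\delta^4$.

In what remains we move them down by $\tau$ and obtain
\[\int_{-\pi}^\pi k(u)\,\Big(\oint\tilde\Psi(x-i\tau)\,\overline{\tilde\Psi(x-u-i\tau)}\Big)\,du,\qquad k(u)\lesssim(1+m|u|)^{-2},\]
where we used $e^{2\lambda}\le N$. The inner integrand does not involve $\det U$. It is a constant times the exponential of
\[\sum_{0<|j|\le\tilde m}\frac{p_j}j\,e^{-ijx}\,\big(e^{-j\tau}-e^{iju+j\tau}\big).\]
The derivative of this sum along a unit vector in the variables $p_j/\sqrt j$ has norm $\lesssim(|u|+1/m)^{1/2}$ in $L^2(dx)$. By the Gaussian Poincar\'e inequality the standard deviation of the whole expression is
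\[\lesssim m^2\delta^2\int_{-\pi}^\pi\frac{(|u|+1/m)^{1/2}}{(1+m|u|)^2}\,du\lesssim\sqrt m\,\delta^2.\]
This establishes (6.4).

From (6.3) and (6.4) we have $\|\Lambda(1)-\sigma^2\|_1=O(\eta)$. Let $B$ be the set where $|\Lambda(1)-\sigma^2|\le1$ and $|X-2\Re\zeta|\le\eta$. The first condition fails with probability $O(\eta)$ for $\gamma$, and also for $\nu$ since it is $\cF$-measurable. The second fails with negligible probability for $\gamma$ and for Haar measure, and so by (6.2) with probability $O(\eta)$ for $\nu$. On $B$,
\[\big|e^{X-\Lambda(1)}-e^{2\Re\zeta-\sigma^2}\big|\le C\,e^{X-\Lambda(1)}\big(|\Lambda(1)-\sigma^2|+\eta\big).\]
Integrating this and using (6.2) gives (i).

For (ii), observe that $\eta/\sigma^2$, $b_2/\sigma$ and $b_1^2b_2/\sigma^3$ are all $O(m^{-1/2}N^{5\ep N})$. This tends to zero if $\ep$ is small enough. So (6.3) and (6.4) give $\Lambda(t/\sigma)\to t^2$ in probability for each real $t$. Hence $X/\sigma$, and with it $2\Re\zeta/\sigma$, tends to a centered normal variable of variance 2. The law of $\zeta$ is invariant under rotation because of the factor $\det U$, and (ii) follows.

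\sect{VII. The distance}

We have $d(n,m)=E_\gamma(1-\oint\cL)_+$, where in this section $\oint$ is the mean over $y_0$. Let us show that for $\sigma^2\le s_0$
\[d(n,m)=E_\gamma\Big(1-e^{-\sigma^2}I_0(2|\zeta|)\Big)_++O\big(\sqrt m\,N^{-(1-\ep)N}\big).\tag{7.1}\]
Set
\[W=\oint1_B\,e^{2\Re\zeta-\sigma^2},\qquad W'=\oint e^{2\Re\zeta-\sigma^2}=e^{-\sigma^2}I_0(2|\zeta|).\]
By Theorem 1(i) it suffices to check that
\[0\le(1-W)_+-(1-W')_+\le C\oint1_{B^c}.\]
If $|\zeta|\le s_0+2$ this holds because the exponential is bounded. If $|\zeta|>s_0+2$ the exponential exceeds 6 on a third of the circle, and so $W\ge1$ unless $\oint1_{B^c}\ge1/6$. This proves (7.1).

\stm{Theorem 2} For each $c>0$, uniformly for $m\ge c\,m_*$ as $n\to\infty$,
\[d(n,m)=(1+o(1))\;\Phi\big(n\,\rho(n/m+1)\big).\]

By passing to subsequences we may assume that $n\rho(N+1)\to s\in[0,\infty]$. Suppose first that $s<\infty$. Then $N\to\infty$ and $N\log N=O(\log m)$, and $\sigma^2\sim n\rho(N+1)$ by (2.6). For small $\ep$ the error in (7.1) is $o(\sigma^2)$. The function
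\[(t,x)\mapsto t^{-1}\big(1-e^{-t}I_0(2\sqrt{tx})\big)_+\]
lies between 0 and 1 and extends continuously to $t=0$, where it equals $(1-x)_+$. By Theorem 1(ii), $|\zeta|^2/\sigma^2$ tends in law to an exponential variable of mean 1. Hence
\[d(n,m)/\sigma^2-\Phi(\sigma^2)/\sigma^2\to0.\]
Since $\Phi(t)/t$ is continuous and positive on $[0,\infty)$, with value $1/e$ at 0, the assertion follows in this case.

Now suppose $s=\infty$. For fixed $t$ let $m_t$ be the least integer with $n\rho(n/m_t+1)\ge t$. By (2.4) this quantity tends to $t$, and $m_t\sim m_*$. The distance is nondecreasing in $m$, so $\liminf d(n,m)\ge\Phi(t)$ by the first case. Letting $t\to\infty$ completes the proof. The limit (1.5) is the special case given by (2.4) and the fact that $N\log N\sim\log n$ when $m\sim m_*$.

\stm{Theorem 3} Uniformly for $1\le m\le m_*$ as $n\to\infty$,
\[\log\big(d(n,m)/m\big)\sim-N\log N.\]

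If $N\log N=O(\log m)$ along a subsequence then $m\ge c\,m_*$ for some $c>0$, and the assertion follows from Theorem 2 and (2.4). So we may assume that $\log m=o(N\log N)$. Then $\sigma\to0$ by (2.5). The first term in (7.1) is at most $\sigma^2$, and (2.5) gives the upper bound.

For the lower bound let $\xi$ be the coefficient of $z^{n+1}$ in $\exp(-\sum_{j\le m}p_jz^j/j)$. Up to sign it is the conditional expectation under $\gamma$, given $p_1,\dots,p_m$, of the Schur function of a single column of length $n+1$. So $E_\gamma|\xi|^2=a_{n+1}$, and this Schur function occurs in $\xi$ with coefficient $\pm a_{n+1}$. It is the only one of degree $n+1$ with more than $n$ rows. Therefore
\[E_\gamma|\xi|^2-E|\xi|^2=a_{n+1}^2\ge\rho(N+1)^2.\]
Let $k\ge2$ be a fixed integer. Cauchy's formula on the circle $|z|^{2m}=N$ gives
\[\big(E_\gamma|\xi|^{2k}\big)^{1/k}\le N^{-N}\exp\Big(k\sum_{j\le m}N^{j/m}/j\Big)\le N^{-N}e^{k(H_m+N)},\]
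and by (2.1) the same bound holds for Haar measure. We apply H\"older's inequality with respect to the absolute value of the difference of the two laws and obtain
\[\rho(N+1)^2\le2\,d(n,m)^{1-1/k}\,N^{-N}e^{k(H_m+N)}.\]
By (2.4) this gives $(1-1/k)\log d(n,m)\ge-(1+o(1))\,N\log N$. Since $k$ is arbitrary, the theorem is proved.

\end{document}
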